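\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}{Question}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Err}{\mathrm{Err}}

\begin{document}
\title{The shattering phase of the spherical pure $p$-spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every $p\geq3$, that the Gibbs measure of the spherical pure $p$-spin glass is shattered if and only if the temperature lies strictly between the static transition $T_s$ and the dynamical transition $T_{sh}$. Inside this interval we index the clusters by critical points and compute their number and mass. For $T\geq T_{sh}$ we show that simulated annealing reaches the Gibbs measure, up to an arbitrarily small relative entropy per spin, in a time independent of the dimension. We also settle the conjecture of Ben Arous and Jagannath in its original form, where the clusters are entire disjoint bands. Its non-shattering half is true. Its shattering half is false, for every $p\geq3$, on an interval of temperatures just below $T_{sh}$.
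\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the geometry of the Gibbs measure of the spherical pure $p$-spin glass. Replica symmetry breaks in this model at a temperature $T_s$. Physicists have long predicted a second transition, at a higher temperature $T_{sh}$ \cite{KT,CHS}. Between the two, the measure should split into exponentially many well-separated clusters, each of exponentially small mass.

Ben Arous and Jagannath \cite{BJ} gave the first proof of a statement of this type. For $T$ slightly above $T_s$, they found exponentially many disjoint bands around critical points which together attain the free energy. They conjectured that such bands exist exactly when $T_s\leq T\leq T_{sh}$, and asked whether the Gibbs measure itself is shattered in that range. El Alaoui, Montanari and Sellke \cite{EMS} proved shattering of the measure for large $p$ and $T_s<T<1/C$, with $C$ a large constant. Auffinger, El Alaoui and Sellke \cite{AES} proved it just above $T_s$ in models with a discontinuous static transition. In the other direction, Kim \cite{Kim} excluded disjoint bands for $T\geq T_{sh}$ when $p=3$, which already disproves the conjecture at its endpoint. For $p\geq4$ he excluded them when $T\geq(\log 2)^{-1/2}$, and for part of the range of overlaps when $T\geq T_{sh}$.

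Here we obtain the whole phase diagram for every $p\geq 3$. To prove shattering, we label a configuration by the optimizer of the Hamiltonian in a cap around it. In the planted model used in \cite{ACO,EMS}, this label is locally constant whenever $T<T_{sh}$.

To exclude shattering, we approximate the Gibbs measure by a measure under which Lipschitz functions concentrate. For $T\geq T_{sh}$ this measure is the output of simulated annealing. Huang, Mohanty, Rajaraman and Wu \cite{HMRW} analyzed annealing, with a much stronger total variation guarantee, above a temperature that is strictly higher than $T_{sh}$. We reach $T_{sh}$ through a stability estimate for the dynamical mean-field equations.

Finally, we use Subag's free energy landscapes \cite{Sub2} to show that near $T_{sh}$ the clusters are too crowded to be enlarged to disjoint bands.

\section{Main results and discussion}

Fix $p\geq3$ and put $\xi(t)=t^p$. Let $\cS_N$ be the sphere of radius $\sqrt N$ in $\mathbb R^N$, with uniform probability measure $dx$, and let $R(x,y)=\langle x,y\rangle/N$. The Hamiltonian is
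\[
H(x)=N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1\cdots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\mathbb R^N,
\]
with i.i.d.\ standard Gaussian coefficients. For $\beta=1/T$ we set
\[
F_N(A;\beta)=\frac1N\log\int_Ae^{\beta H}dx,\qquad F_N(\beta)=F_N(\cS_N;\beta),\qquad \pi_\beta(dx)=e^{\beta H(x)-NF_N(\beta)}dx .
\]
Our sign convention is opposite to that of \cite{BJ}, so their minima are our maxima. Write $F(\beta)=\lim F_N(\beta)$ and $B(x,q,\eta)=\{y\in\cS_N:|R(x,y)-q|\leq\eta\}$. The two critical temperatures are given by
\[
\beta_s=T_s^{-1}=\sup\{\beta:F(\beta)=\beta^2/2\},\qquad \beta_{sh}=T_{sh}^{-1}=\sqrt{\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}}<\beta_s .
\]
Distances are Euclidean, and ``with high probability'' means with probability tending to one.

\begin{defn}\label{def:gibbs}
A \emph{$(c,s)$-shattering} of $\pi_\beta$ is a finite family of Borel sets $C_i\subseteq\cS_N$, at mutual distances at least $s\sqrt N$, such that $\max_i\pi_\beta(C_i)\leq e^{-cN}$ and $\pi_\beta(\cup_iC_i)\geq1-e^{-cN}$.
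\end{defn}

The definition puts no restriction on the shape or size of the clusters.

\begin{thm}\label{thm:main}
Let $p\geq3$. If $T_s<T<T_{sh}$, there are $c,s>0$ such that $\pi_\beta$ has a $(c,s)$-shattering with high probability. If $T\geq T_{sh}$ or $T\leq T_s$, then for all $c,s>0$, with high probability it has none.
\end{thm}

\subsection{A Thouless--Anderson--Palmer decomposition of the Gibbs measure}
The function $Q^{p-2}(1-Q)$ is maximal at $Q_{sh}=\frac{p-2}{p-1}$. The equation
\begin{equation}\label{eq:Q}
\beta^2pQ^{p-2}(1-Q)=1
\end{equation}
has a solution in $(0,1)$ if and only if $\beta\geq\beta_{sh}$. In that case let $Q_\beta$ be its unique solution in $[Q_{sh},1)$. With $g_\beta(t)=\beta^2t^p+t+\log(1-t)$, define
\[
q_\beta=\sqrt{Q_\beta},\qquad E_\beta=\beta q_\beta^p+\sqrt{p(1-Q_\beta)},\qquad \Sigma_\beta=-\tfrac12g_\beta(Q_\beta).
\]
We shall see that $\Sigma_\beta>0$ for $\beta_{sh}\leq\beta<\beta_s$.

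\begin{thm}\label{thm:decomp}
Let $p\geq3$, $T_s<T<T_{sh}$ and $s=(q_\beta-\sqrt{Q_{sh}})/2$. For every $\eta>0$ there is $c>0$ such that the following holds for large $N$ with probability at least $1-e^{-cN}$. There are a set $A_N$ of local maxima of $H$ on $\cS_N$ and Borel sets $(C_x)_{x\in A_N}$ such that:
\begin{enumerate}
\item $|H(x)/N-E_\beta|\leq\eta$ and $C_x\subseteq B(x,q_\beta,\eta)$ for all $x\in A_N$;
\item distinct sets $C_x$ are at distance at least $s\sqrt N$;
\item $\pi_\beta(\cup_xC_x)\geq1-e^{-cN}$;
\item $|\frac1N\log|A_N|-\Sigma_\beta|\leq\eta$, and $|\frac1N\log\pi_\beta(C_x)+\Sigma_\beta|\leq\eta$ for all $x\in A_N$;
\item the points outside $C_x$ within distance $s\sqrt N/3$ of it have mass at most $e^{-cN}\pi_\beta(C_x)$.
\end{enumerate}
\end{thm}

Since $Q_\beta>1/2$, the clusters have diameter less than $\sqrt{2N}$ when $\eta$ is small. They therefore form a shattering decomposition in the sense of \cite[Definition 1]{EMS}. The parameters $(E_\beta,q_\beta)$ are those that arise from the TAP variational problem in \cite{BJ,BS}.

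\subsection{Absence of shattering}
Write $\nabla$ and $\Delta$ for the gradient and Laplacian of $\cS_N$, and $\KL$ for relative entropy. A \emph{schedule} is a deterministic, nondecreasing, piecewise linear function $t\mapsto\beta_t\geq0$ on a bounded interval; finitely many jumps are allowed. Its \emph{output} is the law at the final time, given $H$, of the diffusion with generator
\begin{equation}\label{eq:L}
L_t=\Delta+\beta_t\langle\nabla H,\nabla\,\cdot\,\rangle
\end{equation}
started from $dx$.

\begin{thm}\label{thm:anneal}
Let $p\geq3$, $T\geq T_{sh}$ and $\eps>0$. There are a schedule with values in $[0,\beta]$ and a constant $\Lambda$, both independent of $N$, such that with high probability the output $\nu$ satisfies $\KL(\nu\|\pi_\beta)\leq\eps N$ and $\Var_\nu(u)\leq\Lambda\int|\nabla u|^2d\nu$ for all Lipschitz $u$.
\end{thm}

Put $v(\nu)=\frac1N\sup\Var_\nu(u)$, where the supremum is over $1$-Lipschitz functions $u$.

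\begin{thm}\label{thm:low}
Let $p\geq3$, $T\leq T_s$ and $\eps>0$. With high probability there is a probability measure $\nu$ on $\cS_N$ with $\KL(\nu\|\pi_\beta)\leq\eps N$ and $v(\nu)\leq\eps$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Theorem \ref{thm:decomp}. For the second, Theorems \ref{thm:anneal} and \ref{thm:low} give, with high probability, a measure $\nu$ with $\KL(\nu\|\pi_\beta)\leq cN/10$ and $v(\nu)<s^2/9$. Suppose that $(C_i)$ is a $(c,s)$-shattering. The entropy inequality
\begin{equation}\label{eq:ent}
\nu(A)\leq\frac{\KL(\nu\|\pi)+\log2}{\log(1/\pi(A))}
\end{equation}
shows that each $C_i$, and also the complement of their union, has $\nu$-mass at most $1/9$. We can therefore divide the clusters into two groups whose unions $U,U'$ both have $\nu$-mass at least $1/3$. The function $\min\{\mathrm{dist}(\cdot,U),s\sqrt N\}$ is $1$-Lipschitz and has variance at least $s^2N/9$, a contradiction.
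\end{proof}

The output of every schedule has $v(\nu)=O(1/N)$, by \eqref{eq:PI} below. The same argument thus shows that Theorem \ref{thm:anneal} fails for $T_s<T<T_{sh}$, so its threshold is sharp. That shattering obstructs stable sampling was observed in \cite{EMS}.

\subsection{Disjoint bands}
The notion of shattering in \cite{BJ} is a special case of the following one.

\begin{defn}\label{def:bands}
The landscape is \emph{shattered into bands} at temperature $T$ if there are $q\in(0,1)$, $c>0$ and sequences $\eta_N,\eps_N\to0$ for which the following holds with high probability. There is a finite set $A_N\subseteq\cS_N$ such that the bands $B(x,q,\eta_N)$, $x\in A_N$, are pairwise disjoint, each has Gibbs mass at most $e^{-cN}$, and their union has Gibbs mass at least $e^{-\eps_NN}$.
\end{defn}

The $(E,q,r)$-shattering of \cite[Definition 2.3]{BJ} requires in addition that the centres be critical points of a given energy, with overlaps less than $r$.

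\begin{thm}\label{thm:bands}
For every $p\geq3$ there is $T_1\in(T_s,T_{sh})$ such that the landscape is not shattered into bands at any $T>T_1$, nor at any $T\leq T_s$.
\end{thm}

\subsection{Discussion: clusters versus bands}
Theorem \ref{thm:bands} proves the non-shattering half of \cite[Conjecture 1]{BJ} and disproves the other half on $(T_1,T_{sh}]$. Theorems \ref{thm:main} and \ref{thm:decomp} show that the predicted phase diagram is nevertheless correct once each band is replaced by a suitable subset. In this form they answer \cite[Question 3]{BJ}. The obstruction to disjointness is that a maximum with energy near the threshold $E_\infty=2\sqrt{(p-1)/p}$ has higher points close to it. The arrangement of nearby states was studied non-rigorously in \cite{CGP}.

Near $T_s$ there is no obstruction. There $E_\beta$ is close to the ground state energy, and critical points at that level are nearly orthogonal or antipodal \cite[Corollary 13]{Sub1}. The bands in Theorem \ref{thm:decomp} are then disjoint, and we recover the shattering theorem of \cite{BJ}, now with bands that carry almost all of the mass.

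We leave two problems open.

\begin{question}
At exactly which temperatures in $(T_s,T_{sh})$ is the landscape shattered into bands?
\end{question}

\begin{question}
For all $T>T_{sh}$, does annealing for polynomial time approximate $\pi_\beta$ in total variation?
\end{question}

\section{Free energies, ground states and the planted model}

We begin by recalling some known results. A \emph{model} is a polynomial $f$ with nonnegative coefficients and $f(0)=0$. Its Hamiltonian is the centred Gaussian process with covariance $Nf(R(x,y))$. Denote its limiting free energy by $F(\beta;f)$ and its limiting ground state energy by $\mathrm{GS}(f)=\lim_{\beta\to\infty}F(\beta;f)/\beta$.

The Crisanti--Sommers formula \cite{Tal,Chen} expresses $F(\beta;f)$ as an infimum, over probability measures on $[0,1)$, of functions affine in $\beta^2$. Evaluating it at $\delta_u$ gives
\begin{equation}\label{eq:RS}
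F(\beta;f)\leq\tfrac12\Big(\beta^2(f(1)-f(u))+\frac u{1-u}+\log(1-u)\Big).
\end{equation}
The formula also shows that $F$ is concave in $\beta^2$. Since $F$ is convex in $\beta$, it is differentiable. Since $F(0)=0$ and $F\leq\beta^2/2$, we have $F'(\beta)\leq\beta$.

A model with $f'(0)=0$ is \emph{replica symmetric} at $\beta$ if $F(\beta;f)=\beta^2f(1)/2$. By \cite[Proposition 2.3]{Tal} and \cite{Chen}, this is equivalent to
\begin{equation}\label{eq:test}
\beta^2f(t)+t+\log(1-t)\leq0\qquad\text{for all }t\in[0,1).
\end{equation}
We have $g_\beta'(t)=\frac t{1-t}(\beta^2pt^{p-2}(1-t)-1)$. So for $\beta>\beta_{sh}$, the only local maximum of $g_\beta$ in $(0,1)$ is $Q_\beta$. By \eqref{eq:test}, $\Sigma_\beta>0$ on $[\beta_{sh},\beta_s)$ and $\Sigma_{\beta_s}=0$.

At zero temperature we use two formulas (see \cite{CS,BCNS} for the first and \cite{CS,JT} for the second):
\begin{align}
\mathrm{GS}(f)&=\sqrt{f'(1)}&&\text{if }f'(1)>f''(1),\label{eq:triv}\\
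\mathrm{GS}(f)&=\min_u\frac12\int_0^1\Big(f''u+\frac1u\Big)dt&&\text{if }f'(0)=0.\label{eq:GS}
\end{align}
The minimum is over positive, concave, nonincreasing functions $u$, and it is attained.

For $E\geq E_\infty$, write $E=\frac12E_\infty(w+w^{-1})$ with $w\in(0,1]$. By \cite{ABC}, the expected number of critical points with $H\geq NE$ is $e^{N\Theta(E)+o(N)}$, where
\[
\Theta(E)=\frac12\log(p-1)-\log w-\frac{p-2}{2p}+\frac{w^2}{2p}-\frac{p-1}{2pw^2}.
\]
By \eqref{eq:Q}, $E_\beta$ corresponds to $w^2=(p-1)(1-Q_\beta)$. Substituting this value gives
\begin{equation}\label{eq:theta}
E_{\beta_{sh}}=E_\infty,\qquad\Theta(E_\beta)=\Sigma_\beta .
\end{equation}

Let $D$ denote the Euclidean derivative, and put
\[
K=\max_{\cS_N}\big(|H|/N+|DH|/\sqrt N+\|D^2H\|_{op}\big).
\]
This is a convex, $O(N^{-1/2})$-Lipschitz function of $J$, and its mean is bounded (see e.g.\ \cite{EMS}). Hence $\sup_N\E e^{\lambda K}<\infty$ for every $\lambda$, and $\prob(K>K_0)\leq e^{-N}$ for some constant $K_0$.

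The \emph{planted law} at $\beta$ is
\[
\prob_\beta(dH,d\sigma)=e^{\beta H(\sigma)-N\beta^2/2}\,\prob(dH)\,d\sigma.
\]
Under $\prob_\beta$, the conditional law of $\sigma$ given $H$ is $\pi_\beta$. Also, $\sigma$ is uniform and
\begin{equation}\label{eq:plant}
H=W+\beta N\xi(R(\cdot,\sigma)),
\end{equation}
where $W$ is a $p$-spin Hamiltonian independent of $\sigma$. For rotation invariant quantities we may treat $\sigma$ as fixed. The bounds on $K$ continue to hold. The following transfer principle is standard; compare \cite{ACO,EMS}.

\begin{lem}\label{lem:plant}
Let $\beta,\beta'\leq\beta_s$.
\begin{enumerate}
\item If $\prob_\beta(\mathcal B)\leq e^{-cN}$, then $\pi_\beta\{\sigma:(H,\sigma)\in\mathcal B\}\leq e^{-cN/2}$ outside an event of exponentially small $\prob$-probability.
\item Under $\prob_\beta$, the mean of $F_N(\beta')$ tends to $\beta'^2/2$, and fixed deviations from this value have exponentially small probability.
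\end{enumerate}
\end{lem}

\begin{proof}
The $H$-marginal of $\prob_\beta$ has density $Y=e^{N(F_N(\beta)-\beta^2/2)}$. By Gaussian concentration, $\prob(Y<e^{-\eps N})$ is exponentially small for each $\eps>0$. Markov's inequality applied to $Y\pi_\beta\{\sigma:(H,\sigma)\in\mathcal B\}$ gives (1).

The same lower bound on $Y$ shows that $\prob_\beta(|F_N(\beta')-\beta'^2/2|\leq\eps)\geq e^{-\eps N}/2$ for large $N$. By \eqref{eq:plant}, $F_N(\beta')$ has Gaussian concentration under $\prob_\beta$. Its mean is therefore within $O(\sqrt\eps)$ of $\beta'^2/2$, which gives (2).
\end{proof}

\section{Existence of the shattering phase}

Fix $\beta_{sh}<\beta<\beta_s$. Write $Q,q,E,\Sigma$ for $Q_\beta,q_\beta,E_\beta,\Sigma_\beta$, and put $q_{sh}=\sqrt{Q_{sh}}$. Define
\[
M_\sigma(t)=\frac1N\max\{H(x):x\in\cS_N,\ R(x,\sigma)=t\},\qquad G(t)=\beta t^p+\sqrt{p(1-t^2)}.
\]
This profile is familiar from the spiked tensor model \cite{BMMN,JLM}. The derivative $G'(t)$ has the sign of $\beta^2pt^{2p-4}(1-t^2)-1$. Hence $q$ is the unique maximizer of $G$ on $[q_{sh},1]$, and $G(q)=E$.

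\begin{lem}\label{lem:profile}
Let $\eps>0$ and $Q_{sh}<Q'<Q$. Outside an event of exponentially small $\prob_\beta$-probability,
\begin{equation}\label{eq:good}
M_\sigma\leq G+\eps\ \text{ on }[0,1],\qquad M_\sigma(q)\geq E-\eps,\qquad \pi_\beta\{x:R(x,\sigma)\geq Q'\}\leq e^{-N(\Sigma-\eps)}.
\end{equation}
\end{lem}

\begin{proof}
On $\{K\leq K_0\}$, the maximum and the free energy of $H$ on the slice $\{R(\cdot,\sigma)=t\}$ are equicontinuous in $t$. By Gaussian concentration, it suffices to bound their means for each fixed $t$.

By convexity, $\E(W(x)-W(y))^2=2N(1-R(x,y)^p)\leq p|x-y|^2$ for $x,y\in\cS_N$. Sudakov--Fernique comparison with a linear process gives $\E M_\sigma(t)\leq G(t)$.

On the slice, $W-t^pW(\sigma)$ is a Hamiltonian in dimension $N-1$, up to a factor $1+O(1/N)$. Its model is
\[
f(u)=(t^2+(1-t^2)u)^p-t^{2p}.
\]
Here $f'(1)=p(1-t^2)$ and $f''(1)=p(p-1)(1-t^2)^2$. Thus $f'(1)>f''(1)$ precisely when $q_{sh}<t<1$. Now \eqref{eq:triv} gives $\E M_\sigma(q)\to G(q)$.

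For the last estimate, apply \eqref{eq:RS} with $u=t/(1+t)$, for which $f(1)-f(u)=1-t^p$. Including the spike and the volume of the slice, its contribution to the free energy is at most
\[
\beta^2t^p+\tfrac12\log(1-t^2)+\tfrac12\big(\beta^2(1-t^p)+t-\log(1+t)\big)=\tfrac12\beta^2+\tfrac12g_\beta(t).
\]
The maximum of $g_\beta/2$ on $[Q',1)$ is $-\Sigma$. Integrate over $t$ and use Lemma \ref{lem:plant}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
Take $\zeta\in(0,s)$ small compared with $\eta$ and $Q-Q_{sh}$. Then take $\eps\in(0,\zeta)$ such that $G(t)<E-2\eps$ whenever $t\in[q_{sh},1]$ and $|t-q|\geq\zeta$. Call $\sigma$ \emph{good} if \eqref{eq:good} holds with $Q'=Q-3\zeta$. By Lemmas \ref{lem:profile} and \ref{lem:plant}, outside an event of exponentially small probability the good points have Gibbs mass at least $1-e^{-c_1N}$, for some $c_1>0$.

For good $\sigma$, let $X(\sigma)$ be the set of maximizers of $H$ on the cap $\{R(\cdot,\sigma)\geq q_{sh}\}$. Every $x\in X(\sigma)$ satisfies $|R(x,\sigma)-q|<\zeta$ and $|H(x)/N-E|\leq\eps$. In particular $x$ is interior to the cap, so it is a local maximum of $H$.

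Suppose that $\sigma,\sigma'$ are good and $|\sigma-\sigma'|<s\sqrt N$. Each $x\in X(\sigma)$ has $R(x,\sigma')>q-\zeta-s>q_{sh}$, so it belongs to the cap of $\sigma'$. The same holds with $\sigma$ and $\sigma'$ exchanged. Therefore $X(\sigma)=X(\sigma')$.

Let $x(\sigma)$ be the lexicographically first point of $X(\sigma)$. Let $A$ be the range of this map, and let $C_x$ be the set of good $\sigma$ with $x(\sigma)=x$. These sets are relatively open in the Borel set of good points, and they satisfy (1)--(3).

Next we bound the mass of a cluster. The barycentre of $\nu=\pi_\beta(\cdot\,|\,C_x)$ has overlap at least $q-\zeta$ with $x$. Two independent samples from $\nu$ therefore have mean overlap at least $(q-\zeta)^2\geq Q-2\zeta$. Consequently their overlap is at least $Q-3\zeta$ with probability at least $\zeta$. So some $\sigma\in C_x$ has $\nu\{R(\cdot,\sigma)\geq Q-3\zeta\}\geq\zeta$, and \eqref{eq:good} yields
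\[
\pi_\beta(C_x)\leq\zeta^{-1}e^{-N(\Sigma-\eps)}.
\]

By Markov's inequality and \eqref{eq:theta}, $|A|\leq e^{N(\Sigma+\eta/2)}$ outside an event of exponentially small probability. Discard the clusters of mass less than $e^{-N(\Sigma+\eta)}$. This removes mass at most $e^{-\eta N/2}$.

Finally, the shells in (5) are pairwise disjoint and contain no good points. Discarding the clusters that violate (5) with $c=c_1/2$ therefore removes mass at most $e^{-c_1N/2}$. The remaining clusters satisfy (1)--(5) for some $c>0$. The lower bound on $|A_N|$ follows from (3) and the upper bound on the masses.
\end{proof}

\section{Annealing down to the shattering temperature}

\subsection{The flow}
Let $O_t$ be a Brownian motion on $SO(N)$, normalized so that $O_tx$ has generator $\Delta$. Solve the ordinary differential equation $\dot y_t=\beta_tO_t^{-1}\nabla H(O_ty_t)$. Then $\sigma_t=O_ty_t$ is the diffusion \eqref{eq:L}. Denote its transition operators by $P_{s,t}$.

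Let $M_{s,t}$ be the differential of the flow map $\sigma_s\mapsto\sigma_t$, extended by zero in the normal direction. The noise acts by isometries, so $\|M_{s,t}\|_{op}\leq e^{\beta K(t-s)}$ when the schedule is bounded by $\beta$. It follows that
\[
|\nabla P_{s,t}u|^2\leq e^{2\beta K(t-s)}P_{s,t}|\nabla u|^2.
\]
Combine this with $P_{s,t}u^2-(P_{s,t}u)^2=2\int_s^tP_{s,r}|\nabla P_{r,t}u|^2dr$. We find that the laws $P_{s,t}(x,\cdot)$, and the output $\nu$ of a schedule of length $t$, satisfy
\begin{equation}\label{eq:PI}
\Var(u)\leq(2+2t)e^{2\beta Kt}\,\E|\nabla u|^2 .
\end{equation}
This proves the Poincar\'e inequality in Theorem \ref{thm:anneal}.

To estimate the entropy, we consider a short, slow step. Fix $\beta_0\in[0,\beta_{sh})$ and put
\[
\beta_t=\beta_0+\delta t/\tau,\quad 0\leq t\leq\tau,\qquad\text{where }\tau\geq1,\quad 0\leq\delta\leq\beta_{sh}-\beta_0 .
\]
Define
\[
\cW(H,x)=\frac1N\int_0^\tau\dot\beta_t\,P_{0,t}H(x)\,dt.
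\]
For any initial law $\nu_0$, let $\nu_t=\nu_0P_{0,t}$ and $h_t=\nabla\log(d\nu_t/d\pi_{\beta_t})$. Differentiating the relative entropy gives
\begin{equation}\label{eq:work}
\frac d{dt}\KL(\nu_t\|\pi_{\beta_t})=-\int|h_t|^2d\nu_t-\dot\beta_t\int H\,d\nu_t+N\frac d{dt}F_N(\beta_t).
\end{equation}

Until the end of Section \ref{sec:stab}, $(H,\sigma_0)$ has the planted law $\prob_{\beta_0}$, so that $\nu_0=\pi_{\beta_0}$. The symbol $\E$ averages over all the randomness. Constants implicit in $\lesssim$ depend only on $p$ and $\beta_0$. Terms $o(1)$ vanish as $N\to\infty$ with $\delta,\tau$ fixed, uniformly in the time variables.

\begin{prop}\label{prop:step}
For all sufficiently small $\delta>0$, depending only on $p$ and $\beta_0$, and for all $\tau\geq1$,
\[
\big|\E\cW(H,\sigma_0)-\tfrac12(\beta_\tau^2-\beta_0^2)\big|\lesssim\delta^2/\tau+o(1).
\]
\end{prop}

\subsection{An approximate mode-coupling equation}
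Put
\[
C(t,s)=\E R(\sigma_t,\sigma_s),\qquad e(t)=\frac{\E H(\sigma_t)}N,\qquad I(t)=\frac{\E|h_t(\sigma_t)|^2}N,\qquad \omega(t)=\sqrt{I(t)}+\frac\delta\tau .
\]
By \eqref{eq:work}, the nonnegativity of relative entropy and Lemma \ref{lem:plant}(2),
\begin{equation}\label{eq:diss}
\int_0^{t_1}I(t)\,dt\leq\frac\delta\tau\int_0^{t_1}(\beta_t-e(t))\,dt+o(1)\qquad\text{for }t_1\leq\tau.
\end{equation}

The next lemma is a form of the equations of \cite{CHS,CK}, which were proved at constant temperature in \cite{BDG,DS}. The idea of bounding the violation of the fluctuation--dissipation relation by the entropy production is due to Cugliandolo, Dean and Kurchan \cite{CDK}.

\begin{lem}\label{lem:mct}
For $0\leq s\leq t\leq\tau$,
\begin{gather}
|\beta_t-e(t)|\lesssim\int_0^tC(t,u)^2\omega(u)\,du+o(1),\label{eq:e}\\
\partial_tC(t,s)+C(t,s)+\int_s^t\beta_t\beta_u\xi'(C(t,u))\,\partial_uC(u,s)\,du=\Err(t,s),\label{eq:C}
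\end{gather}
where $|\Err(t,s)|\lesssim\int_0^t\big(C(t,u)^2+C(s,u)^2\big)\omega(u)\,du+o(1)$.
\end{lem}

\begin{proof}
Fix $\sigma_0$, and write $W=\sum_\alpha J_\alpha\psi_\alpha$ in \eqref{eq:plant}, so that $\sum_\alpha\psi_\alpha(y)\psi_\alpha(z)=N\xi(R(y,z))$. Differentiating the flow gives
\begin{equation}\label{eq:duh}
\partial_{J_\alpha}\sigma_t=\int_0^t\beta_uM_{u,t}\nabla\psi_\alpha(\sigma_u)\,du .
\end{equation}

\emph{Concentration of overlaps.} Given $H$ and $\sigma_s$, the variance of $R(\sigma_s,\sigma_t)$ is $O(1/N)$ by \eqref{eq:PI}. Its conditional mean is an $O(N^{-1/2})$-Lipschitz function of $\sigma_s$, so its variance given $H$ is also $O(1/N)$. By \eqref{eq:duh}, its mean given $H$ has a gradient in $J$ of size $O(N^{-1/2})$. All the constants here grow at most exponentially in $K$. The Gaussian Poincar\'e inequality now gives $\Var R(\sigma_s,\sigma_t)=O(1/N)$.

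\emph{Gaussian integration by parts.} Let $\chi(t,u)=\frac1N\E\operatorname{tr}M_{u,t}$. Consider $F_\alpha(x,y)=\psi_\alpha(y)$ or $F_\alpha(x,y)=\langle D\psi_\alpha(y),x\rangle$. Then $\sum_\alpha F_\alpha(x,y)\psi_\alpha(z)=N\Gamma$, where respectively
\[
\Gamma=\xi(R(y,z))\qquad\text{or}\qquad\Gamma=\xi'(R(y,z))R(x,z).
\]
Integrate by parts in $\E\sum_\alpha J_\alpha F_\alpha(\sigma_s,\sigma_t)$ and use \eqref{eq:duh}. This produces the trace of $M_{u,t}$ against the matrix $D_yD_z(N\Gamma)$, and the trace of $M_{u,s}$ against $D_xD_z(N\Gamma)$, evaluated at $(x,y,z)=(\sigma_s,\sigma_t,\sigma_u)$.

The first matrix is $\partial\Gamma/\partial R(y,z)$ times the identity, plus a matrix of bounded rank and norm. The second has the same form with $\partial\Gamma/\partial R(x,z)$. The finite rank terms contribute $O(1/N)$ after normalization, and the overlaps may be replaced by their means. Adding the contribution of the spike, we obtain
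\begin{align*}
e(t)&=\beta_0\xi(C(t,0))+\int_0^t\beta_u\xi'(C(t,u))\chi(t,u)\,du+o(1),\\
b(t,s)&:=\tfrac1N\E\langle DH(\sigma_t),\sigma_s\rangle=\beta_0\xi'(C(t,0))C(s,0)+\int_0^t\beta_u\xi''(C(t,u))C(s,u)\chi(t,u)\,du\\
&\hspace{11em}+\int_0^s\beta_u\xi'(C(t,u))\chi(s,u)\,du+o(1).
\end{align*}

\emph{Fluctuation--dissipation.} Let $m_i=P_{u,t}x_i$, so that $|m|^2\leq N$ and $N\chi(t,u)=\E\sum_i\langle\nabla x_i,\nabla m_i\rangle(\sigma_u)$. The forward and backward equations give
\[
N\partial_uC(t,u)=\E\sum_i\int\big(m_iL_ux_i+2\langle\nabla x_i,\nabla m_i\rangle\big)d\nu_u=N\chi(t,u)-\E\int\langle m,h_u\rangle\,d\nu_u .
\]
In the last step we integrated by parts on the sphere. Thus
\[
|\chi(t,u)-\partial_uC(t,u)|\leq\sqrt{I(u)}.
\]

Now replace $\chi$ by $\partial_uC$ in the formulas for $e$ and $b$. The first integrand becomes $\beta_u\partial_u\xi(C(t,u))$. Integrating by parts in $u$ gives \eqref{eq:e}, since $p\geq3$. In the formula for $b$, add and subtract $\int_s^t\beta_u\xi'(C(t,u))\partial_uC(u,s)\,du$. This completes the derivative $\partial_u[\xi'(C(t,u))C(s,u)]$ on $[0,t]$. Integrating by parts again gives
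\[
b(t,s)=p\beta_tC(t,s)-\int_s^t\beta_u\xi'(C(t,u))\,\partial_uC(u,s)\,du,
\]
up to an error obeying the bound claimed for $\Err$. Finally, $\nabla H(y)=DH(y)-pH(y)y/N$ and $\Delta x_i=-(1-\frac1N)x_i$. Therefore
\[
\partial_tC(t,s)=-C(t,s)+\beta_t\big(b(t,s)-pe(t)C(t,s)\big)+o(1).
\]
Together with \eqref{eq:e}, this proves \eqref{eq:C}.
\end{proof}

\begin{lem}\label{lem:eq}
There is a function $\phi\in C^2[0,\infty)$, positive, decreasing, convex and integrable, with $\phi(0)=-\phi'(0)=1$ and
\begin{equation}\label{eq:phi}
\phi'+\phi+k*\phi'=0,\qquad k=\beta_0^2\xi'(\phi).
\end{equation}
Here $*$ is convolution on $[0,\infty)$. If $\gamma=-\phi'$, then the solution of $y'+y+k*y'=U$ with $y(0)=0$ is $y=\gamma*U$.
\end{lem}

\begin{proof}
Take $\delta=0$. The process is then stationary and reversible, and $\omega=0$. By the spectral theorem, $C(t,0)=\int e^{-\lambda t}\mu_N(d\lambda)$ for a probability measure $\mu_N$ on $[0,\infty)$. This measure has mean $1-1/N$ and bounded second moment. A subsequential limit gives a completely monotone function $\phi$, and \eqref{eq:C} gives \eqref{eq:phi}.

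Letting $t\to\infty$ in \eqref{eq:phi} yields $\phi(\infty)=\beta_0^2p\,\phi(\infty)^{p-1}(1-\phi(\infty))$. Since $\beta_0<\beta_{sh}$, this forces $\phi(\infty)=0$.

The Laplace transform of \eqref{eq:phi} gives $\hat\gamma(z)=1/(z+1+z\hat k(z))$, which proves the last assertion. It also gives $\hat\phi=(1+\hat k)\hat\gamma\leq1+\hat k$. Since $k\leq\phi/2$ outside a bounded interval, $\hat\phi(z)$ stays bounded as $z\downarrow0$. Hence $\phi$ is integrable.
\end{proof}

\subsection{Stability}\label{sec:stab}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $y_s(\ell)=C(s+\ell,s)-\phi(\ell)$. For a horizon $t_1\leq\tau$, define
\[
Z(\ell)=\max_{0\leq s\leq t_1-\ell}\big(|y_s(\ell)|+|y_s'(\ell)|\big),\qquad 0\leq\ell\leq t_1 .
\]
Unless another interval is indicated, norms are taken on $[0,t_1]$. The quantity $\|Z\|_2$ is continuous in $t_1$ and vanishes at $t_1=0$. Suppose that $\|Z\|_2\leq\theta$, where $\delta\leq\theta^2\leq1$. We will show that
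\begin{equation}\label{eq:boot}
\|Z\|_2\lesssim\theta^2+o(1).
\end{equation}

We have $|C(t,u)|\leq\min\{1,(\phi+Z)(|t-u|)\}$ and $\|\phi+Z\|_2\lesssim1$. By \eqref{eq:e},
\begin{equation}\label{eq:L1}
\frac\delta\tau\int_0^{t_1}|\beta_t-e(t)|\,dt\lesssim\frac\delta\tau\|\omega\|_1+o(1)\leq\frac\delta{\sqrt\tau}\|\omega\|_2+o(1).
\end{equation}
With \eqref{eq:diss}, this gives $\|\omega\|_2^2\lesssim\delta\tau^{-1/2}\|\omega\|_2+\delta^2/\tau+o(1)$. Hence, using Cauchy--Schwarz for the second estimate,
\begin{equation}\label{eq:omega}
\|\omega\|_2\lesssim\delta/\sqrt\tau+o(1),\qquad\bar e:=\sup_{s\leq t\leq t_1}|\Err(t,s)|\lesssim\delta/\sqrt\tau+o(1).
\end{equation}

Since $p\geq3$, we have
\[
|\beta_t\beta_u\xi'(C(t,u))-k(t-u)|\lesssim X(t-u),\qquad X:=\delta\phi^2+\phi Z+Z^2 .
\]
Subtract \eqref{eq:phi} from \eqref{eq:C}. We find that $y_s'+y_s+k*y_s'=U_s$, where
\[
|U_s|\lesssim U:=\bar e+X*(\gamma+Z)
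\]
uniformly in $s$. By Lemma \ref{lem:eq}, $y_s=\gamma*U_s$ and $y_s'=U_s+\gamma'*U_s$. Both $\gamma$ and $|\gamma'|$ have integral one on $[0,\infty)$, and $\|\gamma\|_2\leq1$. For every $L\leq t_1$, Young's inequality therefore gives
\begin{align*}
\|Z\|_{L^2[0,L]}\lesssim\|U\|_{L^2[0,L]}&\leq\sqrt\tau\,\bar e+\|X\|_{L^1[0,L]}+\|X\|_1\|Z\|_2\\
&\lesssim\theta^2+o(1)+\int_0^L\phi Z\,d\ell .
\end{align*}

Let $A$ be the overall implicit constant in this display. Split $[0,\infty)$ at points $0=L_0<\dots<L_j=\infty$ so that $\phi$ has $L^2$ norm at most $1/(2A)$ on each piece. The number of pieces depends only on $p$ and $\beta_0$. With $n_i=\|Z\|_{L^2[0,L_i\wedge t_1]}$, we get
\[
n_i\leq A\theta^2+o(1)+A\|\phi\|_2\,n_{i-1}+n_i/2.
\]
Induction on $i$ proves \eqref{eq:boot}.

Choose $\theta$ so small that \eqref{eq:boot} gives $\|Z\|_2\leq\theta/2$ for large $N$. This choice does not depend on $\tau$. By continuity in $t_1$, the bound $\|Z\|_2\leq\theta$ holds up to $t_1=\tau$. Since $\E\cW=\int_0^\tau\dot\beta_te(t)\,dt$, the proposition follows from \eqref{eq:L1} and \eqref{eq:omega}.
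\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anneal}]
Call $\beta$ \emph{reachable} if, for every $\eps>0$, some schedule with values in $[0,\beta]$ achieves $\KL(\nu\|\pi_\beta)\leq\eps N$ with high probability. Clearly $0$ is reachable. Increasing limits of reachable values are reachable, because
\begin{equation}\label{eq:cont}
\KL(\nu\|\pi_\beta)\leq\KL(\nu\|\pi_{\beta'})+2KN|\beta-\beta'|.
\end{equation}
It remains to show that if $\beta_0<\beta_{sh}$ is reachable, then so is $\beta_0+\delta$ for every $\delta$ allowed in Proposition \ref{prop:step}.

Given $\eps$, choose $\tau$ so that $\E\cW\geq\frac12(\beta_\tau^2-\beta_0^2)-\eps$ in the planted model, for large $N$. By \eqref{eq:duh}, $\cW$ is an $O(N^{-1/2})$-Lipschitz function of $J$ on the convex set $\{K\leq K_0\}$. Moreover $|\cW|\leq\delta K$. Gaussian concentration and Lemma \ref{lem:plant}(1) give a constant $c=c(\eps,\tau)>0$ such that, with high probability under $\prob$,
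\[
\pi_{\beta_0}\big\{x:\cW(H,x)<\tfrac12(\beta_\tau^2-\beta_0^2)-2\eps\big\}\leq e^{-cN}.
\]

Now choose a schedule whose output $\nu_0$ has $\KL(\nu_0\|\pi_{\beta_0})\leq\eps'N$, with $\eps'\leq\eps$ much smaller than $c\eps$. By \eqref{eq:ent}, $\int\cW\,d\nu_0\geq\frac12(\beta_\tau^2-\beta_0^2)-3\eps$. Append the slow step to this schedule. Integrating \eqref{eq:work}, we obtain with high probability
\[
\frac1N\KL(\nu_\tau\|\pi_{\beta_\tau})\leq\eps'-\int\cW\,d\nu_0+F_N(\beta_\tau)-F_N(\beta_0)\leq5\eps .\qedhere
\]
\end{proof}

\section{Free energies of bands and equilibrium pairs}

For $Q\in[0,1)$, consider the co-dimension one model
\[
f_Q(t)=(Q+(1-Q)t)^p-Q^p-pQ^{p-1}(1-Q)t.
\]
Set
\[
\cT(Q,\beta)=\tfrac12\log(1-Q)+F(\beta;f_Q),\qquad\Phi(E,Q,\beta)=\beta EQ^{p/2}+\cT(Q,\beta),\qquad\cG(Q)=\mathrm{GS}(f_Q).
\]
We put $\cG(1)=0$. The ground state energy of $H$ is $E_0=\cG(0)$. We need two results of Subag \cite{Sub2}.

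For the first, let $\delta_N\to0$ and $n=n_N\to\infty$ sufficiently slowly. For $|m|^2<N$, let $\mathfrak B(m)$ be the set of $(\sigma^1,\dots,\sigma^n)\in\cS_N^n$ such that
\[
|R(\sigma^i-m,m)|\leq\delta_N|m|/\sqrt N,\qquad|R(\sigma^i,\sigma^j)-R(m,m)|<\delta_N\quad\text{for all }i\neq j.
\]
By \cite[Propositions 1 and 4]{Sub2}, almost surely and uniformly for $R(m,m)$ in compact subsets of $[0,1)$,
\begin{equation}\label{eq:subag}
\frac1{Nn}\log\int_{\mathfrak B(m)}e^{\beta\sum_iH(\sigma^i)}d\sigma^1\cdots d\sigma^n=\frac{\beta H(m)}N+\cT(R(m,m),\beta)+o(1).
\end{equation}

The second is the TAP representation \cite[Theorem 5 and Corollary 6]{Sub2}. It gives $F(\beta)\geq\Phi(E_0,Q,\beta)$ for all $Q$ and $\beta$. Applied to the model $f_{Q_0}$ at its largest multi-samplable overlap $t$, it also gives the following, with $Q=Q_0+(1-Q_0)t$. For every $Q_0\in[0,1)$ there is $Q\in[Q_0,1)$ such that $f_Q$ is replica symmetric at $\beta$ and
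\begin{equation}\label{eq:child}
\cT(Q_0,\beta)=\beta Q^{p/2}\cG(Q_0/Q)+\cT(Q,\beta).
\end{equation}
The first term on the right is zero if $Q=0$. To see this form of the identity, note that $f_{Q_0}(tu)=Q^pf_{Q_0/Q}(u)$, and that the co-dimension one model of $f_{Q_0}$ at overlap $t$ is $f_Q$.

\begin{lem}\label{lem:slab}
Fix $\beta>0$. Almost surely, the following hold along every subsequence, for all $x_N\in\cS_N$.
\begin{enumerate}
\item Suppose that $R(m_N,m_N)\to Q\in(0,1)$, $H(m_N)/N\to h$ and $R(m_N,x_N)\to u$. Then for all $\eps,\beta'>0$,
\[
\liminf F_N(B(x_N,u,\eps);\beta')\geq\beta'h+\cT(Q,\beta').
\]
\item For such $m_N$, there are $y_N\in\cS_N$ with $R(y_N,x_N)\to u$ and $\liminf H(y_N)/N\geq h+\cG(Q)$.
\item Let $B_N=B(x_N,q,\eta_N)$ with $q\in(0,1)$ and $\eta_N\to0$, and suppose that $F_N(B_N;\beta)$ is bounded below. Then there are $m_N$ with $R(m_N,x_N)\to q$, $\limsup R(m_N,m_N)<1$ and
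\[
F_N(B_N;\beta)\leq\beta H(m_N)/N+\cT(R(m_N,m_N),\beta)+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Work on the event that $K\leq K_0$ for large $N$ and that \eqref{eq:subag} holds at $\beta$ and at all rational inverse temperatures. By continuity it suffices to prove (1) for rational $\beta'$.

On $\mathfrak B(m)$, the Gram matrix $(R(\sigma^i-m,\sigma^j-m))_{i,j}$ has operator norm $O(1+n\delta_N)=o(n)$. Hence $\sum_iR(\sigma^i-m,x_N)^2=o(n)$, and all but $o(n)$ of the $\sigma^i$ lie in $B(x_N,u,\eps)$. There are at most $2^n$ choices for the exceptional indices. The free energies of this band and of the sphere are both bounded. So the left side of \eqref{eq:subag} is at most $F_N(B(x_N,u,\eps);\beta')+o(1)$, which proves (1).

For (2), divide the inequality in (1) by $\beta'$, let $\beta'\to\infty$, and diagonalize in $\eps$.

For (3), cut $[-1,1]$ into intervals of length at most $\delta_N^2$. Take $n+n'$ independent samples from $\pi_\beta(\cdot\,|\,B_N)$, where $n'=\lceil\delta_N^{-2}\rceil$. By Ramsey's theorem and exchangeability, all their overlaps lie in a single interval with probability at least some $\kappa(n,\delta_N)>0$. Fix the last $n'$ samples so that the conditional probability is still at least $\kappa$, and let $m_N$ be their average. Then $R(m_N,x_N)\to q$.

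On the event in question, the numbers $R(m_N,m_N)$, $R(\sigma^i,m_N)$ and $R(\sigma^i,\sigma^j)$, for $i\neq j\leq n$, differ by at most $3\delta_N^2$. The first $n$ samples therefore lie in $\mathfrak B(m_N)$. Thus $F_N(B_N;\beta)$ is at most the left side of \eqref{eq:subag} plus $\frac1N\log(1/\kappa)$. This extra term is $o(1)$ if $n$ and $\delta_N$ vary slowly enough. If $R(m_N,m_N)$ approached $1$, the left side of \eqref{eq:subag} would tend to $-\infty$ by a volume bound. This is excluded by assumption, and (3) follows.
\end{proof}

Call $(E,Q)$, with $Q\in(0,1)$, an \emph{equilibrium pair} at $\beta$ if three conditions hold: $f_Q$ is replica symmetric at $\beta$; $Q$ is a local maximum of $\Phi(E,\cdot,\beta)$; and $\beta$ is a local minimum of $F-\Phi(E,Q,\cdot)$.

\begin{lem}\label{lem:pair}
There is at most one equilibrium pair at $\beta$, and there is none if $\beta<\beta_{sh}$. An equilibrium pair satisfies
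\begin{equation}\label{eq:plefka}
\beta^2p(p-1)u^{p-2}(1-u)^2<1\qquad\text{for all }u\in(Q,1).
\end{equation}
If $\beta_{sh}\leq\beta\leq\beta_s$, it equals $(E_\beta,Q_\beta)$, and $F(\beta)-\Phi(E,Q,\beta)=\Sigma_\beta$. If $\beta>\beta_s$, the pair exists, $E=E_0$, and $F(\beta)=\Phi(E,Q,\beta)$.
\end{lem}

\begin{proof}
The free energy of a mixed model is a convex function of the coefficients multiplying its pure Hamiltonians, with $\beta$ absorbed into them. It is bounded above by the annealed free energy, which is smooth. At a replica symmetric point the two agree, so the free energy is differentiable there and has the annealed gradient. We may therefore differentiate $\Phi$ at an equilibrium pair as though
\[
F(\beta;f_Q)=\tfrac12\beta^2\big(1-Q^p-pQ^{p-1}(1-Q)\big).
\]
Put $a=\beta^2pQ^{p-2}(1-Q)$. Stationarity in $Q$ gives
\begin{equation}\label{eq:radial}
\beta pEQ^{p/2-1}=\frac1{1-Q}+(p-1)a .
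\end{equation}
Stationarity in $\beta$ gives $F'(\beta)=EQ^{p/2}+\beta f_Q(1)$. Eliminating $E$, we obtain
\begin{equation}\label{eq:energy}
\beta F'(\beta)-\beta^2=\frac Q{p(1-Q)}-\beta^2Q^{p-1}=\frac{Q(1-a)}{p(1-Q)} .
\end{equation}
Since $F'(\beta)\leq\beta$, we have $a\geq1$, and hence $\beta\geq\beta_{sh}$.

Expanding \eqref{eq:test} for $f_Q$ at $t=0$ gives $(p-1)(1-Q)a\leq1$. Together with $a\geq1$, this forces $Q\geq Q_{sh}$. The function $u^{p-2}(1-u)^2$ is strictly decreasing on $[Q_{sh},1)$, so \eqref{eq:plefka} holds.

The middle expression in \eqref{eq:energy}, viewed as a function of $u=Q$, has derivative
\[
\frac{1-\beta^2p(p-1)u^{p-2}(1-u)^2}{p(1-u)^2}.
\]
By \eqref{eq:plefka}, it is strictly increasing to the right of any equilibrium value of $Q$. So $Q$ is unique, and \eqref{eq:radial} determines $E$.

If $\beta\leq\beta_s$, then $F'(\beta)=\beta$ and $a=1$. Thus $Q=Q_\beta$. Substitution gives $E=E_\beta$ and $\Phi=\frac12\beta^2+\frac12g_\beta(Q_\beta)$.

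If $\beta>\beta_s$, apply \eqref{eq:child} with $Q_0=0$. It gives $Q$ with $f_Q$ replica symmetric and $F(\beta)=\Phi(E_0,Q,\beta)$. Here $Q>0$, since $f_0=\xi$ is not replica symmetric. As $F\geq\Phi(E_0,\cdot,\cdot)$ everywhere, $(E_0,Q)$ is an equilibrium pair.
\end{proof}

\section{The obstruction to disjoint bands}

\begin{proof}[Proof of Theorem \ref{thm:bands}]
Suppose that the landscape is shattered into bands at $\beta$. Fix a realization of the disorder for which Lemma \ref{lem:slab} holds, $K$ is bounded, $F_N\to F$ pointwise, and the family in Definition \ref{def:bands} exists along a subsequence. We pass to further subsequences freely. Lemma \ref{lem:slab} holds for all sequences, so its error terms are uniform over the centres. Write $B_x=B(x,q,\eta_N)$.

\emph{Step 1: enlarging the bands.} Put $\rho=2q^2-1$. If $x\neq x'$ and $R(x,x')\geq\rho$, then some point of $\cS_N$ has overlap exactly $q$ with both. Hence distinct centres have overlap less than $\rho$. There are exponentially many centres, while at most $N+1$ vectors can have pairwise negative overlaps. So $\rho>0$, as observed in \cite{Kim}.

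Let $a_N^2=\rho+1/N$, and let $V_x=\{\sigma\in\cS_N:R(\sigma,x)\geq a_N\}$. If a point lies in $j$ of these caps, with centres $x_1,\dots,x_j$, then
\[
j^2a_N^2\leq\frac1N\Big|\sum_ix_i\Big|^2\leq j+j^2\rho.
\]
Thus $j\leq N$, and for every $\beta'$,
\begin{equation}\label{eq:mult}
\sum_x\pi_{\beta'}(V_x)\leq N.
\end{equation}
Discard the centres with $\pi_\beta(V_x)>2Ne^{\eps_NN}\pi_\beta(B_x)$. The remaining bands have total mass at least $e^{-\eps_NN}/2$, and they satisfy
\begin{equation}\label{eq:max}
F_N(V_x;\beta)\leq F_N(B_x;\beta)+o(1).
\end{equation}
In particular, $F_N(B_x;\beta)$ is bounded below.

\emph{Step 2: finding an equilibrium pair.} Let $m_x$ be given by Lemma \ref{lem:slab}(3). Sort the centres according to the values of $R(m_x,m_x)$ and $H(m_x)/N$, using polynomially many cells, and keep the heaviest class. We may then assume that these values converge uniformly to some $Q_0\in[q^2,1)$ and $h_0$. The total mass of the bands is still $e^{-o(N)}$.

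Take $Q$ from \eqref{eq:child}. Apply Lemma \ref{lem:slab}(2) to $m_x/\sqrt Q$; if $Q=Q_0$, simply normalize $m_x$. We obtain $y_x\in\cS_N$ with
\[
R(y_x,x)\to q/\sqrt Q,\qquad H(y_x)/N\geq Q^{-p/2}h_0+\cG(Q_0/Q)-o(1).
\]
After sorting once more, we may assume that $H(y_x)/N\to E$ uniformly over a set $A'$ of centres whose bands have total mass $e^{-o(N)}$. By Lemma \ref{lem:slab}(3) and \eqref{eq:child},
\[
F_N(B_x;\beta)\leq\Phi(E,Q,\beta)+o(1).
\]

On the other hand, $q>\sqrt\rho$. So for all $Q'$ near $Q$ and all $\beta'>0$, Lemma \ref{lem:slab}(1) applied to $\sqrt{Q'}\,y_x$ gives
\[
F_N(V_x;\beta')\geq\Phi(E,Q',\beta')-o(1).
\]
Take $\beta'=\beta$ and use \eqref{eq:max}. We see that $Q$ is a local maximum of $\Phi(E,\cdot,\beta)$, and that $F_N(B_x;\beta)$ and $F_N(V_x;\beta)$ both tend to $\Phi(E,Q,\beta)$. Consequently
\[
\frac1N\log|A'|\to S:=F(\beta)-\Phi(E,Q,\beta)\geq c>0.
\]
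Now take $Q'=Q$ and use \eqref{eq:mult}. This gives $F(\beta')\geq S+\Phi(E,Q,\beta')$ for all $\beta'$, with equality at $\beta$. Therefore $(E,Q)$ is an equilibrium pair with $S>0$. By Lemma \ref{lem:pair}, we must have $\beta_{sh}\leq\beta<\beta_s$ and $(E,Q)=(E_\beta,Q_\beta)$.

\emph{Step 3: higher points near the threshold.} Let $\lambda\in(0,1)$ satisfy $\lambda^2>2-1/Q_\beta$. Since $q^2\leq Q_\beta$, we have $\lambda q>\sqrt\rho$. Apply Lemma \ref{lem:slab}(2) to $\lambda y_x$. It gives $y_x'\in\cS_N$ with
\[
R(\sqrt{Q_\beta}\,y_x',x)\to\lambda q,\qquad H(y_x')/N\geq\lambda^pE_\beta+\cG(\lambda^2)-o(1).
\]
Lemma \ref{lem:slab}(1), applied to $\sqrt{Q_\beta}\,y_x'$, bounds $F_N(V_x;\beta)$ below by $\Phi(\lambda^pE_\beta+\cG(\lambda^2),Q_\beta,\beta)-o(1)$. Comparing this with the limit found in Step 2, we conclude that
\begin{equation}\label{eq:nec}
\cG(\lambda^2)\leq(1-\lambda^p)E_\beta .
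\end{equation}

However, \eqref{eq:GS} and the arithmetic--geometric mean inequality give
\[
\cG(\lambda^2)\geq\int_0^1\sqrt{f''_{\lambda^2}(t)}\,dt=(1-\lambda^p)E_\infty .
\]
Equality would require the minimizer in \eqref{eq:GS} to be $(f''_{\lambda^2})^{-1/2}$. That function is strictly convex, so the inequality is strict.

Fix $\lambda\in(0,1)$ with $\lambda^2>2-1/Q_{sh}$. The map $\beta\mapsto(E_\beta,Q_\beta)$ is continuous and equals $(E_\infty,Q_{sh})$ at $\beta_{sh}$. So on some interval $[\beta_{sh},\beta_1)$ with $\beta_{sh}<\beta_1<\beta_s$, this $\lambda$ is admissible and \eqref{eq:nec} fails. The theorem follows with $T_1=1/\beta_1$.
\end{proof}

\section{Absence of shattering below the static transition}

We use the weak Poincar\'e inequality of \cite[Section 7]{HMRW}. Suppose that $f'(0)=0$ and
\begin{equation}\label{eq:SL}
\beta^2f''(t)(1-t)^2<1\qquad\text{for all }t\in[0,1).
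\end{equation}
Then, for some constants $C,c>0$ and with high probability, the Gibbs measure $\mu$ of $f$ at $\beta$ satisfies
\[
\Var_\mu(u)\leq C\int|\nabla u|^2d\mu+e^{-cN^{1/5}}(\sup u-\inf u)^2
\]
for all Lipschitz $u$. We need only the consequence that $v(\mu)\to0$. We apply this to a band around the ground state. To handle the randomness of its centre, we adapt the uniform concentration argument of \cite{Sub2}.

\begin{proof}[Proof of Theorem \ref{thm:low}]
By \eqref{eq:cont} we may assume that $\beta>\beta_s$. Choose $Q$ slightly larger than the overlap of the equilibrium pair, so that $\Phi(E_0,Q,\beta)\geq F(\beta)-\eps/2$. By \eqref{eq:plefka} with $u=Q+(1-Q)t$, the model $f_Q$ satisfies \eqref{eq:SL}. Integrating twice and using \eqref{eq:test}, we see that it is also replica symmetric.

Let $\eps_N\to0$ sufficiently slowly. For $|m|^2=NQ$, let $\mathcal P_m$ be the set of probability measures $\nu$ on $\cS_N$ with $v(\nu)\leq\eps_N$ and with barycentre within $\sqrt{\eps_NN}$ of $m$. Define
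\[
\Psi_m=\frac1N\sup_{\nu\in\mathcal P_m}\Big\{\beta\int\big(H-H(m)\big)d\nu-\KL(\nu\|dx)\Big\}.
\]

First fix $m$. For $y\in\cS_N$ orthogonal to $m$, Taylor expansion gives
\[
H(m+\sqrt{1-Q}\,y)=H(m)+\sqrt{1-Q}\,\langle DH(m),y\rangle+\tilde H(y).
\]
Here $\tilde H$ is the Hamiltonian of $f_Q$ in dimension $N-1$, up to a factor $1+O(1/N)$. Let $\mu$ be the Gibbs measure of the latter, so that $v(\mu)\to0$ in probability.

As in the proof of Lemma \ref{lem:pair}, $\partial_\beta F(\beta;f_Q)=\beta f_Q(1)$. Convexity and Gaussian integration by parts then give $\E\int f_Q(R)\,d\mu^{\otimes2}\to0$. Every moment $\int R^jd\mu^{\otimes2}$ is nonnegative, and $f_Q''(0)>0$. Hence $\E\int R^2d\mu^{\otimes2}\to0$, and the barycentre of $\mu$ has norm $o(\sqrt N)$ in probability.

Let $\nu$ be the law of $tm/\sqrt Q+\sqrt{1-t^2}\,y$, where $y\sim\mu$ and $t$ is independent and uniform on $[\sqrt Q,\sqrt Q+1/N]$. With high probability $\nu\in\mathcal P_m$, and the linear term above has mean $o(N)$ under $\nu$. Moreover,
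\[
\KL(\nu\|dx)=\KL(\mu\|dy)-\tfrac N2\log(1-Q)+O(\log N).
\]
Therefore $\Psi_m\geq\cT(Q,\beta)-o(1)$ with high probability.

Next we make this bound uniform in $m$. Let $\nu\in\mathcal P_m$, and let $\sigma,\sigma'$ be independent samples from $\nu$. Both $R(\sigma,\sigma')$ and $R(\sigma,m)$ are within $O(\sqrt{\eps_N})$ of $Q$ in $L^2$. So the linear function $\int(H-H(m))d\nu$ of $J$ has variance
\[
N\int\big(\xi(R(\sigma,\sigma'))-2\xi(R(\sigma,m))+\xi(Q)\big)d\nu^{\otimes2}=O(N\sqrt{\eps_N}).
\]
Thus $\Psi_m$ is an $o(N^{-1/2})$-Lipschitz function of $J$. Fixed deviations from its mean, which does not depend on $m$, have superexponentially small probability. By rotating measures, we also see that $|\Psi_m-\Psi_{m'}|=O(K|m-m'|/\sqrt N)$. A union bound over a net of size $e^{O(N)}$ now gives $\inf_m\Psi_m\geq\cT(Q,\beta)-o(1)$ with high probability.

Finally, take $m=\sqrt Q\,x$, where $x$ maximizes $H$ on $\cS_N$. Let $\nu\in\mathcal P_m$ be a near optimizer of $\Psi_m$. Then $v(\nu)\leq\eps_N$, and with high probability
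\[
\frac1N\KL(\nu\|\pi_\beta)=F_N(\beta)-\frac{\beta H(m)}N-\Psi_m+o(1)\leq F(\beta)-\Phi(E_0,Q,\beta)+o(1)\leq\eps .\qedhere
\]
\end{proof}

\end{document}
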